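\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Cy}{\mathcal{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}

\begin{document}

\title{Finiteness of singularities and genericity of the splash\\ for the one-phase Muskat problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe all the singularities of the periodic one-phase Muskat problem in two dimensions. Every chord-arc initial curve in $H^s$, $s>3/2$, produces only finitely many singular points in space-time. The set of curves that break down is the closure of an open set on which the first singularity is a single splash with quadratic contact. Its interior is exactly the set of curves that splash. Its boundary is nonempty and consists of the curves whose only singularities are cusps. We also prove that the singular times of the planar Hele-Shaw flow are isolated.
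\end{abstract}

\section{Introduction}

The purpose of this paper is to determine how the 2D one-phase Muskat problem can break down. We prove that a solution has finitely many singularities in its whole life, and that the splash is the only stable form of first breakdown. The curves that splash are separated from the globally smooth ones by a threshold on which cusps appear.

Castro, C\'ordoba, Fefferman and Gancedo \cite{CCFG} found an open set of $H^3$ curves that end in a splash: the interface stays smooth and touches itself. Their curves are small perturbations of one that already has a self-intersection, and they follow the evolution with a conformal map that opens the contact point. To treat arbitrary curves we use a different change of variables. Near any singular point it turns the problem into a thin obstacle problem, and the singular points become multiple zeros of a holomorphic function.

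The model is the following. A fluid with density $\rho_0>0$ and viscosity $\mu_0>0$ fills a region $D(t)$ of a porous medium, and the rest of the medium is dry. Its velocity $v$ and pressure $p$ satisfy
\begin{equation}\label{darcy}
\mu_0v=-\nabla p-(0,\rho_0),\quad \nabla\cdot v=0\quad\text{in }D(t),\qquad p=0\quad\text{outside }D(t).
\end{equation}
The boundary moves with the fluid, and $v\to0$ as $x_2\to-\infty$. We normalize $\rho_0=\mu_0=1$ and work on the cylinder $\Cy=\T\times\R$, where $\T=\R/2\pi\mathbb Z$. Fix $s>3/2$. Let $\X$ be the space of chord-arc curves $z_0$ with $z_0(\alpha)-(\alpha,0)\in H^s(\T)$, with the $H^s$ topology. We write $D_0$ for the region below $z_0$, and $M_-$, $M_+$ for the least and greatest heights of $z_0$.

As in \cite[Section 7]{CCFG}, gravity is removed by passing to $\Omega_t=D(t)+(0,t)$. The pressure $p_t$ is then the Green function of $\Omega_t$ with pole at $x_2=-\infty$, normalized so that $p_t+x_2$ is bounded there, and extended by zero. The boundary advances with normal velocity $|\nabla p_t|$. The Rayleigh-Taylor condition $|\nabla p_t|>0$ holds on any $C^{1,\alpha}$ interface, by Hopf's lemma. The function $u^t=\int_0^tp_\tau\,d\tau$ solves
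\begin{equation}\label{obs}
\begin{gathered}
u^t\geq0,\qquad \Delta u^t=\chi_{\{u^t>0\}\setminus D_0}\quad\text{in }\Cy,\\
u^t+tx_2\ \text{ is bounded as }x_2\to-\infty,\qquad u^t=0\ \text{ for large }x_2,
\end{gathered}
\end{equation}
and $\Omega_t=\{u^t>0\}$. This formulation goes back to Elliott and Janovsk\'y \cite{EJ}, and was developed for \eqref{darcy} by Alazard and Koch \cite{AK}. It defines a solution for all time, which agrees with the classical one while the latter exists. After a splash, it keeps the pressure equal to zero in the trapped dry regions.

When the initial curve is a graph there is no breakdown. Dong, Gancedo and Nguyen \cite{DGN} proved global well-posedness for Lipschitz graphs, and \cite{AK} gives global smoothness for graphs in subcritical Sobolev spaces. For general data, \cite{AK} shows that the interface is eventually analytic, and conjectures that this is so after a time equal to the width of a strip containing the initial interface. C\'ordoba and Pernas-Casta\~no \cite{CP} excluded self-intersection along an arc. For two fluids of equal viscosity, Gancedo and Strain \cite{GS} excluded the splash.

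At a fixed time, the possible singularities of a planar obstacle problem were classified by Sakai \cite{S1,S2}. Explicit Hele-Shaw flows passing through a cusp are due to Howison \cite{Ho}, and the flow starting at a cusp is studied in \cite{S3}. Less is known about how often singularities occur. For the planar Hele-Shaw flow, Figalli, Ros-Oton and Serra \cite{FRS} proved that the singular times have Hausdorff dimension at most $1/4$. Franceschini and Zato\'n \cite{FZ} then showed that they are countable. Recently Collins, Kim and Munoz \cite{CKM} described, for the flow with a source and in any dimension, the space-time shape of the singularities that are not of collision type.

We call $(\xi,t)$, with $t>0$, a \emph{singular point} if $\xi\in\pa\Omega_t$ and the dry set $K_t=\Cy\setminus\Omega_t$ has density zero at $\xi$. The three types below are described in suitable Cartesian coordinates $(x,y)$ centered at $\xi$. In each case $m\geq1$ is an integer, and $f,g$ are analytic with $f(0)>0$ and $g(0)=0$.
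\begin{itemize}
\item A \emph{splash} of order $N=4m$: locally $K_t=\{|y-g(x)|\leq x^{2m}f(x)\}$.
\item A \emph{cusp} of order $N=4m+1$: locally $K_t=\{x\leq0,\ |y-g(x)|\leq|x|^{2m+1/2}f(x)\}$.
\item A \emph{collapse} of order $N=4m-2$: the point $\xi$ is isolated in $K_t$, and $u^t$ is comparable to $(y-g(x))^2+x^{2m}$.
\end{itemize}
Our first result holds for every initial curve.

\begin{thm}\label{finite}
Let $z_0\in\X$.
\begin{enumerate}
\item[(a)] The solution has finitely many singular points, and each is a splash, a cusp or a collapse. At nonsingular times $t>0$ the interface is analytic, satisfies the Rayleigh-Taylor condition and solves \eqref{darcy} classically.
\item[(b)] No singular time exceeds $M_+-M_-$. This is false in general for $\theta(M_+-M_-)$ with any $\theta<1$.
\item[(c)] Before the first singular time $T_*$ the interface is a single chord-arc curve. The singular points at time $T_*$ are splashes or cusps. As $t\uparrow T_*$, the two arcs that form a splash converge in $C^\infty$, while near a cusp the curvature is unbounded.
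\end{enumerate}
\end{thm}

Let $\B\subset\X$ be the set of curves that break down, that is, whose solution has a singular point. Let $\OO\subset\B$ be the set of curves with exactly one singular point at time $T_*$, this point being a splash of order $4$. The main theorem is the following.

\begin{thm}\label{main}
\begin{enumerate}
\item[(a)] The set $\OO$ is open and nonempty, and $\overline{\OO}=\B$.
\item[(b)] A curve lies in the interior of $\B$ if and only if its solution has a splash at some time. The boundary of $\B$ is nonempty, and consists exactly of the curves in $\B$ whose singular points are all cusps.
\item[(c)] Let $\G$ be the set of curves whose singular points, if any, occur at distinct times and are splashes of order $4$ or collapses of order $2$. Then $\G$ is open and dense in $\X$.
\end{enumerate}
\end{thm}

For $s=3$, part (a) says that the open set in the theorem of \cite{CCFG} can be taken dense in the set of all curves that break down. By part (b) it cannot be the whole of that set, because smooth curves can also break down by forming a cusp. Theorem \ref{finite}(b) confirms the conjecture of \cite{AK} for the present class of data. We make no claim about higher dimensions or surface tension.

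The finiteness comes from a local statement. By a \emph{local solution} we mean a function $v\geq0$ with $\Delta v=\chi_{\{v>0\}}$ in an open subset of $\R^2$. Its singular points are defined by the same density condition.

\begin{thm}\label{local}
Let $u_k\to u$ locally uniformly be local solutions in the same open set, and suppose that for each $k$ either $u_k\geq u$ or $u_k\leq u$. If singular points of $u_k$ converge to a point $\xi$ of that set, then there is a neighborhood of $\xi$ in which $u_k=u$ for all large $k$.
\end{thm}

In particular, the countable set of singular times in \cite{FZ} is locally finite; see Corollary \ref{HS}.

Several of our ingredients are borrowed. The list of singularities is Sakai's; we derive it again because we need it for all nearby solutions at once. Holomorphic maps built from $\nabla u$ appear in \cite{LS,S1}, and Legendre transforms in \cite{KN}. Squaring the complex gradient in the thin obstacle problem is a device of Lewy \cite{Le}. That problem arises in \cite{FS} as a second blow-up at singular points, whereas here the reduction is exact. Theorem \ref{local} is modelled on the theorem of Hardt and Simon \cite{HS} for minimal hypersurfaces. For equilibrium measures on the line in an analytic field, singular parameter values were shown to be isolated by Kuijlaars and McLaughlin \cite{KM}.

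The proofs are arranged as follows. Section 2 collects the properties of \eqref{obs}, and section 3 contains the change of variables. Theorem \ref{local} is proved in section 4 and Theorem \ref{finite} in section 5. In section 6 we linearize with respect to the initial curve and obtain Theorem \ref{main}(c). In section 7 we perturb the cusps and finish the proof of Theorem \ref{main}. Section 8 treats the Hele-Shaw flow.

\section{The Muskat problem as a family of obstacle problems}

In this section we prove the basic estimates for \eqref{obs} and exclude singularities at short times. We call a point \emph{wet} if the solution is positive there, and \emph{dry} otherwise. We use the following facts about local solutions \cite{C1,C2,KN,PSU}.
\begin{itemize}
\item[(F1)] They satisfy interior $C^{1,1}$ bounds and are closed under locally uniform limits. If $\xi\in\overline{\{v>0\}}$ and $\overline{B_r(\xi)}$ lies in the domain, then $\sup_{B_r(\xi)}v\geq r^2/4$.
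\item[(F2)] At a free boundary point $\xi$, the functions $r^{-2}v(\xi+r\zeta)$ converge as $r\to0$. At a singular point the limit is a nonnegative quadratic form with Laplacian $1$. At the other points, called regular, it is $\frac12(\zeta\cdot e)_+^2$ with $|e|=1$.
\item[(F3)] Near a regular point the free boundary is an analytic arc. If $v_k\to v$ locally uniformly, then in a fixed neighborhood of that point the free boundaries of $v_k$ are regular arcs for large $k$, and they converge in $C^\infty$.
\end{itemize}
Thus, if $v_k\to v$, limits of singular points are singular, and any compact subset of the interior of $\{v=0\}$ is dry for $v_k$ when $k$ is large. The end $x_2=-\infty$ of $\Cy$ is conformally a puncture. Hence the maximum principle applies to subharmonic functions that are bounded above there.

\begin{prop}
Problem \eqref{obs} has a unique solution, which is nondecreasing in $t$ and in $D_0$. The set $\Omega_t$ is connected. For $0\leq\tau<t$, with $\Omega_0=D_0$,
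\begin{gather}
\overline{D_0}\cup\{x_2<M_-+t\}\subset\Omega_t\subset\{x_2<M_++t\},\label{strip}\\
(t-\tau)p_\tau\leq u^t-u^\tau\leq(t-\tau)p_t,\label{squeeze}\\
\pa_{x_2}u^t\leq0\quad\text{in }\{x_2\geq M_+\}.\label{mono}
\end{gather}
Let $\tilde u^{\tilde t}$ correspond to $\tilde D_0$, and let both solutions vanish for $x_2\geq L$. If $G_L$ is the Green function of $\{x_2<L\}$, then in that set
\begin{equation}\label{stab}
|u^t-\tilde u^{\tilde t}|\leq|t-\tilde t|(L-x_2)+\int_{D_0\triangle\tilde D_0}G_L(\cdot,\xi)\,d\xi.
\end{equation}
\end{prop}

\begin{proof}
In $\{u^t>\tilde u^{\tilde t}\}$ we have $\Delta(u^t-\tilde u^{\tilde t})\geq\chi_{\tilde D_0}-\chi_{D_0}$. Therefore $\Delta(u^t-\tilde u^{\tilde t})_+\geq-\chi_{D_0\setminus\tilde D_0}$, and the maximum principle gives uniqueness, monotonicity and \eqref{stab}. For $D_0=\{x_2<M\}$ the solution is $\frac12(M+t-x_2)_+^2-\frac12(M-x_2)_+^2$. Comparison with it gives the bounds on the height in \eqref{strip}.

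For existence (see also \cite{AK}), set $u^t=v+t(M_--1-x_2)_+$, where $v$ minimizes
\[
\frac12\int_{\Cy}|\nabla v|^2+\int_{\Cy\setminus D_0}v-t\int_{\{x_2=M_--1\}}v
\]
among nonnegative functions that vanish for $x_2\geq M_++t+1$. The comparison above shows that this last constraint is inactive.

Since $u^t$ is subharmonic, every component of $\Omega_t$ is unbounded, so there is only one. The function $u^t-u^\tau$ is nonnegative, harmonic in $\Omega_\tau$, subharmonic in $\Omega_t$ and zero outside $\Omega_t$. This gives \eqref{squeeze}. As $u^t\geq tp_0$ and $u^t\in C^1$, Hopf's lemma for $C^{1,\alpha}$ domains shows that $u^t>0$ on $\pa D_0$. Finally, for $l\geq M_+$ the function $(u^t(x_1,x_2)-u^t(x_1,2l-x_2))_+$ is subharmonic in $\{x_2>l\}$. It vanishes at $x_2=l$ and for large $x_2$, so it is zero. This gives \eqref{mono}.
\end{proof}

By \eqref{stab}, $u^t$ depends continuously on $(z_0,t)$, locally uniformly in $\Cy$. By \eqref{strip}, it is a local solution near its free boundary.

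\begin{prop}\label{short}
Let $z_k\to z_0$ in $\X$ and $t_k\downarrow0$. For large $k$, the interface of $z_k$ at time $t_k$ is a single curve without singular points. These curves converge to $\pa D_0$ in $C^1$.
\end{prop}

\begin{proof}
Let $D_k$ be the initial domains, $u_k$ the solutions at time $t_k$, and $\Omega_k=\{u_k>0\}$. Take a smooth compactly supported vector field $Y$ that points strictly outward on $\pa D_0$. Let $D_k^\tau$ be the image of $D_k$ under its flow at time $\tau$. For large $k$ and small $\tau\geq0$ these domains are uniformly $C^{1,\alpha}$, and the distance from each point of $\pa D_k^\tau$ to $D_k$ is comparable to $\tau$. Their pressures $p_k^\tau$ are uniformly $C^{1,\alpha}$ up to the boundary \cite[Section 8.11]{GT}.

Since $u_k\leq t_k(M_++1-x_2)_+$, (F1) shows that $\Omega_k$ lies within distance $C\sqrt{t_k}$ of $D_k$. Let $\tau_k$ be the least number with $\Omega_k\subset D_k^{\tau_k}$. By \eqref{squeeze},
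\begin{equation}\label{barrier}
t_kp_k^0\leq u_k\leq t_kp_k^{\tau_k}.
\end{equation}
At a point of $\pa\Omega_k\cap\pa D_k^{\tau_k}$, (F1) gives $c\tau_k^2\leq Ct_k\tau_k$. Hence $\tau_k\leq Ct_k$.

Take any $\xi_k\in\pa\Omega_k$ and a nearest point $\xi_k'\in\pa D_k$. Along a subsequence $\xi_k'\to\xi'$. Use coordinates $\zeta=(x,y)$ in which the outer normal at $\xi'$ is $(0,1)$, and put $\sigma=|\nabla p_0(\xi')|>0$. By \eqref{barrier}, a subsequence of $t_k^{-2}u_k(\xi_k'+t_k\zeta)$ converges locally uniformly to a function $v$ with
\[
\sigma(-y)_+\leq v\leq\sigma(C-y)_+,\qquad\Delta v=\chi_{\{v>0,\ y>0\}}.
\]
Let $v_*=\frac12(\sigma-y)_+^2-\frac12(-y)_+^2$. Then $|v-v_*|$ is bounded and subharmonic in $\R^2$ and vanishes for large $y$, so $v=v_*$. By (F1) and (F3), $\xi_k$ is regular for large $k$, and the normal there tends to the normal at $\xi'$.

Thus $\pa\Omega_k$ is smooth, and $Y$ crosses it transversally from wet to dry at every point. Each trajectory of $Y$ through the collar therefore meets it exactly once, and the result follows.
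\end{proof}

We now relate \eqref{obs} to \eqref{darcy}. Since $p_t$ is monotone in $t$, \eqref{squeeze} gives $u^t=\int_0^tp_\tau\,d\tau$. Hence $\pa_t\chi_{\Omega_t}=\Delta p_t$ in the sense of distributions. On an interval without singular times, (F3) shows that $\pa\Omega_t$ depends continuously on $t$ in $C^\infty$, and $\Delta p_t$ is the measure $|\nabla p_t|\,ds$ on $\pa\Omega_t$. So the interface moves with normal velocity $|\nabla p_t|$, and its topology does not change. Conversely, a classical solution satisfies $\pa_t\chi_{\Omega_t}=\Delta p_t$, and integration in time gives \eqref{obs}. With Proposition \ref{short} we also obtain:
\begin{equation}\label{conn}
\text{if there is no singular time in $(0,t]$, then $K_t$ is connected.}
\end{equation}

\section{Transformation to a thin obstacle problem}

Here we construct one change of variables that applies to all solutions close to a given singular one. We begin with the problem to which it leads.

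Write $w=a+ib=\rho e^{i\theta}$ and $B_r^+=\{|w|<r,\ b>0\}$. A \emph{Signorini solution} is a function $U$, harmonic in $B_r^+$ or in the upper half-plane and $C^1$ up to the real axis, such that
\[
U\geq0,\qquad U_b\leq0,\qquad UU_b=0\qquad\text{on the real axis}.
\]
Its contact set is $I=\{a:U(a)=0\}$. Put $F=U_a-iU_b$ and $Q=F^2$. On the axis $U_aU_b=0$, so $Q$ is real there and extends holomorphically by reflection. At real points, $Q<0$ implies $U=0$, and $Q>0$ implies $U>0$ and $U_b=0$. The \emph{order} of a contact point is the order of vanishing of $Q$. The point is \emph{singular} if its order is at least $2$.

Suppose that $0$ is a contact point of finite order $N\geq1$. Then $F=\kappa w^{N/2}R(w)$ near $0$, where $\kappa^4=1$ and $R$ is holomorphic and positive on the axis. To the right of $0$, $F$ lies in $(0,\infty)\cup i(0,\infty)$. To the left, it lies in $(-\infty,0)\cup i(0,\infty)$. Up to the reflection $a\mapsto-a$, this leaves three cases:
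\begin{equation}\label{table}
\begin{array}{c|c|c|c|c}
N \bmod 4&\kappa&I\text{ near }0&\gamma&\phi_j(\theta),\ j\geq0\\ \hline
2&1&\{0\}&0&\cos j\theta\\
1&1&(-\infty,0]&1/2&\cos(j+\frac12)\theta\\
0&i&\R&1&\sin(j+1)\theta
\end{array}
\end{equation}
The \emph{model boundary conditions} are the homogeneous Dirichlet condition on the half-axes contained in the third column, and the homogeneous Neumann condition on the others. A harmonic function in a half-annulus with these conditions expands in the modes $\rho^{\pm(\gamma+j)}\phi_j(\theta)$. When $\gamma+j=0$ the two modes are $1$ and $\log\rho$. Note that $|\phi_j|\leq(2j+1)\phi_0$ on $[0,\pi]$. We always write $\lambda=1+N/2$.

Now let $\zeta=x+iy$, $S=[-1,1]^2$, and
\[
P(\zeta)=\tfrac12\big((1-\beta)x^2+\beta y^2\big),\qquad\tfrac12\leq\beta\leq1.
\]
For a local solution $v$ in $B_5$ and $|w|<1/4$ define
\begin{gather*}
\Phi_w(x,y)=v(x,y)-\tfrac12(x-a)^2-by+\tfrac12b^2,\qquad V(w)=\max_{|x|\leq1}\min_{|y|\leq1}\Phi_w(x,y),\\
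U(w)=\tfrac12\big(V(w)+V(\bar w)\big),\qquad T(\zeta)=x-v_x+iv_y.
\end{gather*}

\begin{prop}\label{chart}
There is $\ep_0=\ep_0(\beta)>0$ such that the following holds whenever $|v-P|\leq\ep_0$ in $B_5$.
\begin{enumerate}
\item[(a)] $U$ is a Signorini solution in $B_{1/4}^+$. There is an analytic function $g$ such that
\begin{equation}\label{dry}
\{v=0\}\cap S\cap\{|x|<\tfrac14\}=\big\{x\in I,\ |y-g(x)|\leq\sqrt{-Q(x)}\big\}.
\end{equation}
\item[(b)] $T$ maps the wet points of $S\cap T^{-1}(B_{1/4})$ conformally onto $B_{1/4}\setminus I$. The inverse $\zeta(w)=x(w)+iy(w)$ extends continuously to $I$ from each side, and $V_a-iV_b=\zeta(w)-w$.
\item[(c)] If $\tilde v$ is a second such solution, then for nonreal $w$
\begin{equation}\label{env}
(\tilde v-v)(x(w),\tilde y(w))\leq(\tilde V-V)(w)\leq(\tilde v-v)(\tilde x(w),y(w)).
\end{equation}
If $v\leq\tilde v$ and $U=\tilde U$, then $v=\tilde v$ in $B_{1/8}$.
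\end{enumerate}
\end{prop}

\begin{proof}
\emph{Convexity.} Fix a small $\delta>0$ and let $E=\{P\leq\delta\}\cap B_5$, whose area tends to $0$ with $\delta$. Consider
\[
D_h=h^{-2}\big(v(x,y+h)+v(x,y-h)-2v(x,y)\big).
\]
If $\ep_0$ and $h$ are small, interior estimates give $|T(\zeta)-\beta\zeta|<1/8$ in $B_4$, $D_h\geq1/4$ in $B_4\setminus E$, and $v\leq2\delta$ in $E$. The function $D_h$ is superharmonic in the wet set and nonnegative on the dry set, so its negative part is subharmonic. In $B_4$ that negative part is bounded by (F1) and supported in $E$. Hence $D_h\geq-C|E|$ in $B_3$.

Let $\zeta_0\in B_2$ be wet. The function
\[
H=D_h-\tfrac1{20}\big(v-\tfrac14|\zeta-\zeta_0|^2\big)
\]
is superharmonic in the wet part of $B_1(\zeta_0)$ and nonnegative at dry points. It is nonnegative on $\pa B_1(\zeta_0)\setminus E$ because $v\leq5$ there, and on $\pa B_1(\zeta_0)\cap E$ because $\delta$ is small. So $H(\zeta_0)\geq0$. It follows that $v$ is convex in $y$ in $B_2$, with $v_{yy}>0$ and $v_{xx}=1-v_{yy}<1$ at wet points. Since $v_x=0$ on the dry set, $x-v_x$ is strictly increasing on horizontal lines. Thus $\Phi_w$ is strictly concave in $x$ and convex in $y$ on $S$.

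\emph{Saddle points.} By the minimax theorem $\Phi_w$ has saddle points in $S$. The bound on $T-\beta\zeta$ shows that they are interior, so they are the solutions of $T(\zeta)=w$. They form a vertical segment, whose abscissa $x(w)$ is continuous in $w$ by uniqueness. If one saddle point is wet, it is the only one, because $v_{yy}>0$ there. A dry point $(x,y)$ is a saddle point exactly when $w=x$.

Let $I$ be the set of $a\in(-\frac14,\frac14)$ for which $S$ contains a dry point $(a,y)$. We have $V=0$ on $I$, and $V(a)\geq\min_yv(a,y)>0$ at the other real points. So $I$ is the contact set of $U$. In the wet set $T$ is holomorphic, with $T'=v_{yy}+iv_{xy}\neq0$. Hence the saddle point $\zeta(w)$ is holomorphic off $I$. Differentiating $V=\Phi_w(\zeta(w))$ gives $V_a-iV_b=\zeta(w)-w$. In particular $V$ is harmonic off $I$.

\emph{Boundary behavior.} The odd part $V-U$ is continuous, and harmonic off the axis, so it is harmonic in $B_{1/4}$. Put $g=-\pa_b(V-U)|_{b=0}$. In $B_{1/4}^+$ the function $F$ is bounded. Its real part $\frac12(x(w)+x(\bar w))-a$ tends to $0$ at points of $I$, and its imaginary part tends to $0$ at the other real points. So $\Ima F^2$ tends to $0$ on the whole diameter, and $Q=F^2$ extends holomorphically to $B_{1/4}$. Its square root $F$ is then continuous up to the diameter. This proves (b).

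For $a\in I$, the limits $y(a\pm i0)=g(a)\mp U_b(a+i0)$ belong to the dry segment over $a$. If $(a,y)$ is any point of that segment, then
\[
V(a+ib)\leq\max_x\Phi_{a+ib}(x,y)=\tfrac12b^2-by,
\]
with equality at $b=0$. Hence $y(a-i0)\leq y\leq y(a+i0)$. This gives $U_b(a+i0)\leq0$ and \eqref{dry}, and proves (a).

\emph{Comparison.} The saddle inequalities give $\tilde V\leq\tilde\Phi_w(\tilde x,y)$ and $V\geq\Phi_w(\tilde x,y)$. This is the upper bound in \eqref{env}, and the lower bound is symmetric. If $v\leq\tilde v$ and $U=\tilde U$, then $\tilde V-V$ is nonnegative and odd, hence zero. Then $\tilde\zeta(w)=\zeta(w)$, and $v=\tilde v$ at these points. They include all points of $B_{1/8}$ where $\tilde v>0$. At the remaining points both functions vanish.
\end{proof}

By (F2), after a rigid motion and a scaling $v\mapsto r^{-2}v(r\,\cdot)$, Proposition \ref{chart} applies near any singular point, to the given solution and to all solutions uniformly close to it. We call this a \emph{chart}. By \eqref{env}, $U$ is a monotone and Lipschitz function of $v$ in the uniform norm. Since $Q$ is uniformly bounded, $v_k\to v$ implies $Q_k\to Q$ locally uniformly.

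Formula \eqref{dry} shows that the singular points of $v$ in the chart are the points $(a,g(a))$ with $a$ a singular contact point of $U$. If $Q\equiv0$, the dry set is the graph of $g$. Otherwise the three rows of \eqref{table} give a collapse, a cusp and a splash of order $N$.

For the first row this needs a short computation. At an isolated contact point $a_0$ the function $V$ is harmonic, and $\Rea\zeta'(a_0)=1+V_{aa}(a_0)\geq1$. So $v$ is analytic at $\zeta(a_0)$, with $v_{yy}=\Rea(1/\zeta')>0$. On the image of the real axis $v_y=0$ and $v=U+\frac12U_a^2$, which is comparable to $|a-a_0|^\lambda$. This is the form stated in the introduction.

The order does not depend on the chart. At a splash or a cusp $\xi$, the dry area in $B_r(\xi)$ is comparable to $r^\lambda$. At a collapse, $\lambda$ is the least exponent for which $v\geq c|\zeta-\xi|^\lambda$ near $\xi$.

\section{Ordered solutions near a singular point}

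The goal of this section is Theorem \ref{local}. The idea is to rescale at the size of the cluster of zeros of $Q_k$.

\begin{lem}\label{blow}
Let $U_k\to U$ be Signorini solutions in a half-disc, with $Q_k\to Q$ locally uniformly. Suppose that $0$ is a contact point of $U$ of finite order $N\geq2$, and that $a_k\to0$ are singular contact points of $U_k$. Let $r_k$ be the largest modulus of the $N$ zeros of $Q_k$ near $0$, and assume $r_k>0$. Then, along a subsequence,
\[
r_k^{-\lambda}U_k(r_kw)\to W,\qquad r_k^{-\lambda}U(r_kw)\to W_0,
\]
locally in $C^1$ in the closed upper half-plane. Both limits are Signorini solutions and satisfy the model boundary conditions for $|a|>1$. The function $W_0$ is homogeneous of degree $\lambda$. The function $W$ is not, and it has a singular contact point.
\end{lem}

\begin{proof}
Let $Q=q_0w^N+\cdots$. Factoring out the zeros, we see that a subsequence of $r_k^{-N}Q_k(r_kw)$ converges to a polynomial $q=q_0w^N+\cdots$ of degree $N$. All its zeros lie in the closed unit disc, and at least one lies on the circle.

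Continuous square roots of equi-Lipschitz functions on a convex set are equi-H\"older. So the rescaled gradients are locally equicontinuous up to the axis. The rescaled functions vanish at $a_k/r_k\in[-1,1]$. We obtain a limit $W$ with $(W_a-iW_b)^2=q$, and a limit of $a_k/r_k$ is a singular contact point of $W$. For real $|a|>1$ the sign of $q(a)$ is that of $q_0a^N$, which gives the boundary conditions. Since $q\neq q_0w^N$, $W$ is not homogeneous of degree $\lambda$. The statements about $W_0$ follow from \eqref{table}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
The point $\xi$ is singular for $u$. In a chart at $\xi$ we get singular contact points $a_k\to0$ of $U_k$. If the conclusion fails, Proposition \ref{chart}(c) gives a subsequence and a sign $\sigma$ with $\sigma(U_k-U)>0$ in $B_{1/4}^+$.

If $Q\equiv0$, then $U\equiv0$. If $Q\not\equiv0$ and $r_k=0$, then $a_k=0$. In both cases $U_k-U$ and its gradient vanish at $a_k$, which contradicts Hopf's lemma. So Lemma \ref{blow} applies, and $D=\sigma(W-W_0)$ is positive in the upper half-plane.

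For $\rho>1$ expand $D=\sum_jd_j(\rho)\phi_j(\theta)$. Positivity gives $d_0>0$ and $|d_j|\leq C_jd_0$. So the growing modes with $j\geq1$ are absent:
\[
D=d_0(\rho)\phi_0+\sum_{j\geq1}c_j\rho^{-\gamma-j}\phi_j.
\]
Here $d_0=A\rho^\gamma+B\rho^{-\gamma}$, or $d_0=A\log\rho+B$ if $\gamma=0$. Either $A>0$, or $A=0$ and $B>0$. Since $\lambda>\gamma$, we get $\lambda d_0-\rho d_0'\geq c\rho^{-\gamma}$ for large $\rho$. The sum over $j\geq1$ and its derivative $\rho\pa_\rho$ are $O(\rho^{-\gamma-1})\phi_0$. Therefore the function
\[
Z=\sigma(\lambda W-aW_a-bW_b)=\lambda D-\rho\pa_\rho D
\]
is nonnegative for large $\rho$.

The even extension of $Z$ is continuous, vanishes on the contact set of $W$, and is harmonic elsewhere. So $Z\geq0$ everywhere. Also $Z\not\equiv0$, because $W$ is not homogeneous of degree $\lambda$. Let $a_*$ be a singular contact point of $W$. Hopf's lemma gives $Z(a_*+ib)\geq cb$ for small $b>0$.

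On the other hand, $W$ and $bW_b$ are $O(b^2)$ at $a_*+ib$. The same is true of $W_a$. This is clear if the order of $a_*$ is at least $4$. By \eqref{table} the only other possibility is order $2$, and then $W_a=\Rea\big(ibR(a_*+ib)\big)$ with $R(a_*)$ real. So $Z(a_*+ib)=O(b^2)$, a contradiction.
\end{proof}

\section{Finiteness of the singular set}

We now prove Theorem \ref{finite}, together with a stability property of splashes and collapses that will be needed later.

First, the case $Q\equiv0$ never occurs for \eqref{obs}. Indeed, consider the points near which $K_t$ is an analytic arc. They form an open subset of $\pa\Omega_t$. This subset is also closed, because limits of singular points are singular and singular points of finite order are isolated. If it were nonempty, it would contain a closed curve with wet points on both sides. This is impossible, since $\Omega_t$ is connected. So every singular point is a splash, a cusp or a collapse.

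In particular, $\Omega_t$ contains a disc tangent at each point of its boundary. For $t'>t$ the function $u^{t'}-u^t$ is $C^1$, and it is positive and harmonic in $\Omega_t$. Hopf's lemma gives $\pa\Omega_t\subset\Omega_{t'}$. Hence
\begin{equation}\label{strict}
\text{a point of $\pa\Omega_t$ is wet at later times, and interior to the dry set at earlier times.}
\end{equation}

Next let $t>M_+-M_-$. By \eqref{strip} and \eqref{mono}, $\pa_{x_2}u^t\leq0$ near $\pa\Omega_t$. At a singular point the blow-up would then be $\frac12x_1^2$, so the $x$-axis of the chart would be vertical. Thus $V_a=u_x(\zeta(w))$, and with it $\Rea F$, would have one sign in $B_{1/4}^+$. By \eqref{table} this is impossible for $N\geq2$. So $t$ is not a singular time. Moreover $K_t$ is connected, by \eqref{mono}.

Together with Proposition \ref{short} and \eqref{stab}, this gives the following compactness property:
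\begin{equation}\label{cpt}
\begin{gathered}
\text{if $z_k\to z_0$ and $(\xi_k,t_k)$ is a singular point for $z_k$,}\\
\text{then a subsequence of $(\xi_k,t_k)$ converges to a singular point for $z_0$.}
\end{gathered}
\end{equation}
In particular $\B$ is closed, and the singular points of each solution form a compact set.

Suppose that distinct singular points $(\xi_k,t_k)$ of one solution converge to $(\xi,t)$. At a fixed time singular points are isolated, so $t_k\neq t$ for large $k$. By Theorem \ref{local}, $u^{t_k}=u^t$ in a fixed neighborhood of $\xi$. This contradicts \eqref{squeeze}, since for large $k$ that neighborhood meets both $\Omega_t$ and $\Omega_{t_k}$. The singular set is therefore finite. With the end of section 2, this proves (a).

For (c), the interface is a single curve for $t<T_*$ by Proposition \ref{short} and the end of section 2. The set $K_{T_*}=\bigcap_{t<T_*}K_t$ is connected: after truncation at a large height, it is a decreasing intersection of compact connected sets. So there is no collapse at time $T_*$.

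In a chart at a splash, the functions $U^t$ with $t\leq T_*$ all vanish on a fixed real interval around $0$. By odd reflection they converge smoothly as $t\uparrow T_*$, and so do the arcs $y=g^t\mp U^t_b$. In a chart at a cusp, the rightmost dry point at time $t<T_*$ tends to the cusp, and the tangent there is parallel to the $y$-axis. If the curvature stayed bounded, $K_{T_*}$ would contain an arc through the cusp with that tangent, which it does not. This proves (c).

\medskip

For the optimality in (b), fix $0<\delta<1$. Let $\Gamma$ be the polygonal arc with vertices $(0,0)$, $(0,1)$, $(1,1)$, $(1,1-\delta)$. Choose a smooth curve such that $D_0$ contains $\{x_2<0\}\cup\Gamma$ and lies in an $\ep$-neighborhood of this set. Then $M_+-M_-\leq1+\ep$. At time $t=1-\delta/2$ the boundary of the rectangle $[0,1]\times[1-\delta,1]$ is wet, by \eqref{strip}. As $\ep\to0$, \eqref{stab} shows that $u^t$ tends to the flat solution. By (F1), the point $(\frac12,1-\frac\delta4)$ is then dry for small $\ep$.

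So $K_t$ is disconnected, whereas the dry set is connected at large times. Hence there is a singular time at least $1-\delta/2$, and the proof of Theorem \ref{finite} is complete. The example also shows that $\B\neq\emptyset$. Retracting the hook gives a path in $\X$ from this curve to a flat one, which is not in $\B$. Hence $\pa\B\neq\emptyset$.

\begin{prop}\label{trap}
If the solution from $z_0$ has a splash at time $t_0$, then for each $t>t_0$ all curves close enough to $z_0$ have a singular time in $(0,t]$. If it has a collapse at time $t_0$, the same holds for some $t<t_0$.
\end{prop}

\begin{proof}
It is enough to find a Jordan curve in $\Omega_t$ with interior points of $K_t$ on both sides. This configuration persists for nearby data, and then \eqref{conn} applies.

At a splash $\xi$, take a short segment through $\xi$ transversal to the two arcs. As $\Omega_{t_0}$ is connected, a piece of this segment around $\xi$ can be completed to a Jordan curve in $\Omega_{t_0}\cup\{\xi\}$. The two dry horns at $\xi$ lie on opposite sides of it. By \eqref{strict}, this curve works for $t$ slightly larger than $t_0$. At a collapse $\xi$, a small circle around $\xi$ works for $t$ slightly smaller than $t_0$, again by \eqref{strict}.
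\end{proof}

\section{Linearization with respect to the initial curve}

In this section we compute the effect of a perturbation of $z_0$ on a singular point, and deduce Theorem \ref{main}(c).

Fix $z_0$, and a chart at each of its singular points. Let $(\xi,t_0)$ be one of them. Write $u$, $\Omega$, $p$ for the solution, domain and pressure at time $t_0$, and $G$ for the Green function of $\Omega$. We express all functions in the coordinates of the chart, and ignore the positive constants due to its scaling.

Suppose that, near $\xi$, a function $h$ is bounded and harmonic in $\Omega$ and vanishes at the regular points of $\pa\Omega$. Then
\[
h^e(w)=\tfrac12\big(h(\zeta(w))+h(\zeta(\bar w))\big)
\]
is bounded and harmonic in a small half-disc, and satisfies the model boundary conditions. Therefore
\[
h^e=\sum_{j\geq0}\ell_j(h)\,\rho^{\gamma+j}\phi_j(\theta).
\]
Each $\ell_j(h)$ is a multiple of the integral of $h^e\phi_j$ over any small half-circle. In particular $\ell_0(p)>0$.

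For $X\in C^\infty(\T;\R^2)$, let $\nu_X$ be the image under $z_0$ of the measure $X\cdot\pa_\alpha^\perp z_0\,d\alpha$. Here $\pa_\alpha^\perp z_0$ is the tangent vector rotated so as to point out of $D_0$. Define
\[
\Lambda_j^\xi(X)=\ell_j(G\nu_X),\qquad j=0,1.
\]
By \eqref{strict}, the point $\xi$ determines $t_0$.

\begin{prop}\label{indep}
The functionals $\Lambda_0^\xi,\Lambda_1^\xi$, with $\xi$ running over all singular points of the solution, are linearly independent.
\end{prop}

\begin{proof}
We have $\Lambda_j^\xi(X)=\int k_j^\xi\,d\nu_X$, where $k_j^\xi(\xi')=\ell_j(G(\cdot,\xi'))$. This kernel is harmonic in $\Omega$. It is bounded outside each neighborhood of $\xi$, because $G\leq G_L$.

Take $\xi'=\zeta(\omega)$ with $\omega=\rho'e^{i\pi/4}$ and $\rho'\to0$. Let $G_*(w,\omega)$ be the Green function of the upper half-plane with the model boundary conditions. For $\rho<\rho'$,
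\[
G_*(w,\omega)=\frac1\pi\sum_{j\geq0}\frac{(\rho/\rho')^{\gamma+j}}{\gamma+j}\,\phi_j(\theta)\phi_j(\pi/4),
\]
where the first term is replaced by $-\frac1\pi\log\rho'$ if $\gamma=0$. The difference $2G(\cdot,\xi')^e-G_*(\cdot,\omega)$ is harmonic in a fixed half-disc and satisfies the model conditions. On the half-circle it is bounded uniformly in $\omega$, since $G\leq G_L$ and $T$ is Lipschitz. So its coefficients are bounded. It follows that $k_1^\xi(\xi')$ is comparable to $(\rho')^{-\gamma-1}$. Likewise $k_0^\xi(\xi')$ is comparable to $(\rho')^{-\gamma}$, or to $\log(1/\rho')$ if $\gamma=0$. Hence every nontrivial combination of $k_0^\xi$ and $k_1^\xi$ is unbounded near $\xi$.

Suppose that a nontrivial combination of the functionals vanishes. The same combination of the kernels then vanishes on $\pa D_0$, and so in $D_0$. Let $(\xi,t_0)$ be an earliest singular point that appears in it. By unique continuation the combination vanishes in $\Omega_{t_0}$. Near $\xi$ the terms belonging to the other points are bounded, which is a contradiction.
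\end{proof}

Now let
\begin{equation}\label{pert}
z_k=z_0+\ep_kX+o(\ep_k)\ \text{ in }H^s,\qquad\ep_k\downarrow0,
\end{equation}
and let $t_k\to t_0$. Let $u_k$ be the solution from $z_k$ at time $t_k$, and $U_k$ its transform in the chart. Put $\eta_k=\ep_k+|t_k-t_0|$. Passing to a subsequence, assume that $(t_k-t_0)/\eta_k\to A$ and $\ep_k/\eta_k\to B$. Then $|A|+B=1$.

\begin{prop}\label{lin}
The functions $(U_k-U)/\eta_k$ are uniformly bounded, and converge pointwise in $B_{1/4}^+$ to $h^e$, where $h=Ap+BG\nu_X$.
\end{prop}

\begin{proof}
Let $D_k$ be the initial domains and $h_k=(u_k-u)/\eta_k$. We have $|D_k\triangle D_0|\leq C\ep_k$, and $(\chi_{D_k}-\chi_{D_0})/\ep_k\to\nu_X$ weakly. By \eqref{stab}, $h_k$ is bounded in $L^1_{loc}$, and locally uniformly bounded away from $\pa D_0$. On compact subsets of $\Omega$ we have $-\Delta h_k=(\chi_{D_k}-\chi_{D_0})/\eta_k$ for large $k$. So a subsequence converges in $L^1_{loc}(\Omega)$, and locally uniformly in $\Omega\setminus\pa D_0$, to a function $h$ with $-\Delta h=B\nu_X$. The maximum principle below the height $M_--1$ shows that $h+Ax_2$ is bounded there.

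Let $\xi'$ be a regular point of $\pa\Omega$, and let $B_r(\xi'')$ be a small dry disc tangent at $\xi'$. Near this disc $|h_k|$ is subharmonic and uniformly bounded. For each $r'<r$ it vanishes on $B_{r'}(\xi'')$ when $k$ is large. Comparing with a logarithm and letting $k\to\infty$ and $r'\to r$, we get $|h|\leq C\log(|\cdot-\xi''|/r)$ in $\Omega$ near $\xi'$.

Thus $h-Ap-BG\nu_X$ is bounded and harmonic in $\Omega$, and vanishes at all but finitely many boundary points. It is therefore zero. For nonreal $w$ we have $\zeta_k(w)\to\zeta(w)\in\Omega$, so the conclusion follows from \eqref{env}.
\end{proof}

\begin{prop}\label{persist}
Suppose in addition that $u_k$ has singular points $\xi_k\to\xi$ of the same order $N$ as $\xi$. Then $\ell_0(h)=0$. If $N\geq5$, then also $\ell_1(h)=0$.
\end{prop}

\begin{proof}
Since $|U_k-U|\leq C\eta_k$, gradient estimates give $|Q_k-Q|\leq C\eta_k/|b|$ in $B_{1/5}$. On $|w|=r$ we have $|w^2-r^2|=2r|b|$. The maximum principle for $(w^2-r^2)(Q_k-Q)$ then gives $|Q_k-Q|\leq C\eta_k$ in a fixed disc.

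Write $Q_k=(w-a_k)^NR_k$ and $Q=w^NR_0$, with $R_0(0)\neq0$. From $Q_k^{(N-1)}(a_k)=0$ we get $|a_k|\leq C\eta_k$. Hence $|R_k-R_0|\leq C\eta_k$ on a small fixed circle, and so inside it. Taking square roots,
\[
|F_k-F|\leq C\eta_k(|w|+\eta_k)^{N/2-1}.
\]
Since $U_k(a_k)=U(0)=0$, integration gives $|U_k-U|\leq C\eta_k(|w|+\eta_k)^{N/2}$. Thus $h^e=O(|w|^{N/2})$. By \eqref{table}, $N/2>\gamma$ in all cases, and $N/2>\gamma+1$ if $N\geq5$.
\end{proof}

\begin{lem}\label{low}
Let $\xi$ be a singular point of order $N$ of a local solution. In a fixed neighborhood of $\xi$, the singular points of any sufficiently close solution have order at most $N$. If $N\leq4$, there is at most one such point, and it has order $N$.
\end{lem}

\begin{proof}
By Hurwitz's theorem, the function $\tilde Q$ of the nearby solution has exactly $N$ zeros in a small disc $B_r$. As order $3$ does not occur, it remains to exclude a contact point $a$ of order $2$ when $N=4$. In that case $\tilde Q(\pm r)<0$, so $\tilde U(\pm r)=0$. On each side of $a$ there is then a maximal interval in which $\tilde U>0$. The function $\tilde Q$ vanishes at the far end of each interval, and at an interior maximum of $\tilde U$ in each. Together with the double zero at $a$, this gives six zeros, which is too many.
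\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c)]
The set $\G$ is open by \eqref{cpt} and Lemma \ref{low}. Let $N(z)$ be the largest order of a singular point of the solution from $z$, with $N(z)=0$ if there is none. The same two statements show that $N(z)$ is upper semicontinuous.

Suppose that a nonempty open set does not meet $\G$, and choose $z_0$ in it with $N(z_0)$ minimal. Then $N(z)$ is constant near $z_0$. Take any $X$, let $z_k=z_0+X/k$, and pass to subsequences as needed.

If $N(z_0)\geq5$, singular points of $z_k$ of order $N(z_0)$ converge to a singular point $\xi$ of the same order. By Proposition \ref{persist},
\[
A\ell_0(p)+B\Lambda_0^\xi(X)=0,\qquad A\ell_1(p)+B\Lambda_1^\xi(X)=0.
\]
If $N(z_0)\leq4$, then $z_k$ has two singular points at the same time. By Lemma \ref{low} they converge to distinct simultaneous singular points $\xi,\xi'$, and the orders are preserved. By Proposition \ref{persist},
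\[
A\ell_0^\xi(p)+B\Lambda_0^\xi(X)=0,\qquad A\ell_0^{\xi'}(p)+B\Lambda_0^{\xi'}(X)=0.
\]

In both cases $B\neq0$, because $\ell_0(p)>0$ and $|A|+B=1$. Eliminating $A$, we find that $X$ satisfies one of finitely many linear equations. These equations are nontrivial by Proposition \ref{indep}. A real vector space is not a finite union of proper subspaces, so we have a contradiction.
\end{proof}

\section{Perturbing the cusps and concluding the proof}

It remains to show that a cusp is removed by perturbing to one side, while breakdown persists on the other side. At a cusp $(\xi,t_0)$ define
\[
L^\xi=\Lambda_1^\xi-\frac{\ell_1(p)}{\ell_0(p)}\Lambda_0^\xi.
\]
By Proposition \ref{indep}, the functionals $L^\xi$ of the different cusps are linearly independent. In the setting of Proposition \ref{lin},
\begin{equation}\label{elim}
\ell_0(h)=0\quad\Longrightarrow\quad B>0\ \text{ and }\ \ell_1(h)=BL^\xi(X).
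\end{equation}

\begin{prop}\label{cusp}
Let $(\xi,t_0)$ be a cusp for $z_0$, and let $z_k$ be as in \eqref{pert}.
\begin{enumerate}
\item[(a)] If $L^\xi(X)<0$, then $z_k\in\B$ for large $k$.
\item[(b)] If $L^\xi(X)>0$, then for large $k$ the solution from $z_k$ has no singular point in a fixed neighborhood of $(\xi,t_0)$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $r>0$ so small that $Q$ has no zero in $0<|w|\leq r$. Then $Q(-r)<0<Q(r)$.

(a) Suppose that $z_k\notin\B$ along a subsequence. For $t$ near $t_0$ and $k$ large, the contact set of $U_k^t$ contains $-r$ and does not contain $r$. By \eqref{conn} and \eqref{dry}, it meets $[-r,r]$ in an interval $[-r,a_k(t)]$. The function $a_k$ is nonincreasing. It is continuous, because the interface moves smoothly. By \eqref{strict}, for each small $\delta>0$ and large $k$ we have $a_k(t_0-\delta)>0>a_k(t_0+\delta)$. So there are times $t_k\to t_0$ with $a_k(t_k)=0$.

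At these times $U_k$ satisfies the model conditions in $B_r^+$, so it expands in the functions $\Rea w^{j+1/2}$, $j\geq0$. The coefficient of $\Rea w^{1/2}$ is zero because $U_k$ is $C^1$. The coefficient of $\Rea w^{3/2}$ is nonnegative because $U_k\geq0$ on the axis. For $U$ both coefficients vanish. Proposition \ref{lin} gives $\ell_0(h)=0$ and $\ell_1(h)\geq0$, which contradicts \eqref{elim}.

(b) Suppose that, along a subsequence, singular points $(\xi_k,t_k)$ converge to $(\xi,t_0)$. Let $r_k$ be as in Lemma \ref{blow}. In the half-annulus $r_k<|w|<r$ both $U_k$ and $U$ satisfy the model conditions, so
\[
U_k-U=\sum_{j\in\mathbb Z}d_{j,k}\Rea w^{j+1/2}.
\]
Computing the coefficients on two fixed half-circles and using Proposition \ref{lin}, we get $d_{j,k}/\eta_k\to\ell_j(h)$ for $j\geq0$. By \eqref{elim}, either $\ell_0(h)\neq0$ or $\ell_1(h)>0$. In particular $r_k>0$ for large $k$, since $r_k=0$ would force $d_{0,k}=d_{1,k}=0$.

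Let $W,W_0$ be given by Lemma \ref{blow}. For $|w|>1$,
\[
W-W_0=\sum_{j\in\mathbb Z}\delta_j\Rea w^{j+1/2},\qquad\delta_j=\lim_kd_{j,k}\,r_k^{j+1/2-\lambda}.
\]
If $\ell_0(h)\neq0$, then $d_{j,k}=O(|d_{0,k}|)$ for each $j\geq1$, so $\delta_j=0$ for $j\geq1$. If $\ell_1(h)>0$, the same reasoning gives $\delta_1\geq0$ and $\delta_j=0$ for $j\geq2$. In both cases
\begin{equation}\label{asym}
W=W_0+\delta_1\Rea w^{3/2}+\delta_0\Rea w^{1/2}+O(|w|^{-1/2}),\qquad\delta_1\geq0.
\end{equation}

We now identify $W$. Write $N=4m+1$, so that the complex gradient of $W_0$ is $cw^{2m+1/2}$ with $c>0$. The Taylor coefficients of $(1-\tau)^{-1/2}$ are $\beta_j=\frac1\pi\int_0^1\tau^j(\tau(1-\tau))^{-1/2}d\tau$. For $e\in\R$ set
\[
\Pi_e(w)=\sum_{j=0}^{2m}\beta_je^jw^{2m-j}=\frac1\pi\int_0^1\frac{w^{2m+1}-(\tau e)^{2m+1}}{w-\tau e}\,\frac{d\tau}{\sqrt{\tau(1-\tau)}}.
\]
This polynomial is nonnegative on $\R$, and strictly positive if $e\neq0$. Let
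\[
\tilde F=\sqrt{w-e}\,\big(c\Pi_e(w)+\tfrac32\delta_1\big),\qquad\tilde W=\Rea\int_e^w\tilde F.
\]
Then $\tilde W$ is a Signorini solution with contact set $(-\infty,e]$. At infinity,
\[
\tilde F=cw^{2m+1/2}+\tfrac32\delta_1w^{1/2}-\big(c\beta_{2m+1}e^{2m+1}+\tfrac34\delta_1e\big)w^{-1/2}+O(|w|^{-3/2}).
\]
Choose $e$ so that the coefficient of $w^{-1/2}$ equals $\delta_0/2$. Then $\tilde W$ satisfies \eqref{asym}; there is no constant term because $\tilde W$ vanishes on $(-\infty,e]$.

The even extension of $|W-\tilde W|$ is subharmonic and tends to zero at infinity. Hence $W=\tilde W$. If $e=\delta_1=0$, then $W=W_0$. Otherwise $c\Pi_e+\frac32\delta_1>0$ on $\R$, and $W$ has no singular contact point. Both alternatives contradict Lemma \ref{blow}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
A curve that splashes at some time is interior to $\B$, by Proposition \ref{trap}. Conversely, let $z_0\in\B$ have no splash. Choose $X$ with $L^\xi(X)>0$ at all its cusps, and let $z_k=z_0+X/k$.

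Suppose that there is a collapse, and let $t_0$ be the earliest time at which one occurs. By Proposition \ref{trap} and \eqref{cpt}, singular points of $z_k$ accumulate at a singular point of $z_0$ earlier than $t_0$. That point is a cusp, contrary to Proposition \ref{cusp}(b). So all singular points of $z_0$ are cusps. By \eqref{cpt} and Proposition \ref{cusp}(b), $z_k\notin\B$ for large $k$. Hence $z_0\in\pa\B$. We saw in section 5 that $\B$ is closed and that $\pa\B\neq\emptyset$, so (b) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Let $z_0\in\OO$ and $z_k\to z_0$. By Proposition \ref{trap} and \eqref{cpt}, $z_k\in\B$ for large $k$ and $T_*(z_k)\to T_*(z_0)$. The first singular points of $z_k$ therefore converge to the splash of $z_0$. By Lemma \ref{low} there is exactly one of them, and it has order $4$. So $\OO$ is open.

By Theorem \ref{finite}(c) we have $\G\cap\B\subset\OO\subset\B$, and $\B$ is closed and nonempty. It remains to approximate each $z_0\in\B$ by curves in $\G\cap\B$. If $z_0$ is interior to $\B$, this follows from the density of $\G$. Otherwise $z_0$ has a cusp $\xi$, and we choose $X$ with $L^\xi(X)<0$. By density there are curves $z_k\in\G$ with $z_k=z_0+X/k+o(1/k)$. They belong to $\B$ for large $k$, by Proposition \ref{cusp}(a).
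\end{proof}

\section{A remark on the Hele-Shaw flow with injection}

Theorem \ref{local} uses neither gravity nor periodicity. It therefore applies in the setting of \cite[Theorem 1.2]{FRS} and \cite{FZ}.

\begin{cor}\label{HS}
Let $O\subset\R^2$ be a bounded open set with Lipschitz boundary. For $t>0$, let $u^t$ be the local solution in $\R^2\setminus\overline O$ with bounded support and $u^t=t$ on $\pa O$. Then each compact subinterval of $(0,\infty)$ contains only finitely many times at which $u^t$ has a singular point.
\end{cor}

\begin{proof}
For $\tau<t$ the maximum principle gives $0\leq u^t-u^\tau\leq t-\tau$. Every component of $\{u^\tau>0\}$ reaches $\pa O$, so $u^t>u^\tau$ in $\{u^\tau>0\}$. For $t$ in a compact subinterval, the free boundaries stay in a compact subset of $\R^2\setminus\overline O$. Infinitely many singular times would thus give singular points $(\xi_k,t_k)\to(\xi,t)$ with $t_k\neq t$. By Theorem \ref{local}, $u^{t_k}=u^t$ near $\xi$ for large $k$. This contradicts the strict monotonicity.
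\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} T. Alazard and H. Koch, The Hele-Shaw semi-flow, arXiv:2312.13678.

\bibitem{C1} L. A. Caffarelli, The regularity of free boundaries in higher dimensions, \emph{Acta Math.} 139 (1977).

\bibitem{C2} L. A. Caffarelli, The obstacle problem revisited, \emph{J. Fourier Anal. Appl.} 4 (1998).

\bibitem{CCFG} A. Castro, D. C\'ordoba, C. Fefferman and F. Gancedo, Splash singularities for the one-phase Muskat problem in stable regimes, \emph{Arch. Ration. Mech. Anal.} 222 (2016); arXiv:1311.7653.

\bibitem{CKM} C. Collins, I. Kim and S. Munoz, Space-time geometry of Hele-Shaw flow, arXiv:2608.16509.

\bibitem{CP} D. C\'ordoba and T. Pernas-Casta\~no, Non-splat singularity for the one-phase Muskat problem, arXiv:1409.2483.

\bibitem{DGN} H. Dong, F. Gancedo and H. Q. Nguyen, Global well-posedness for the one-phase Muskat problem, \emph{Comm. Pure Appl. Math.} 76 (2023).

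\bibitem{EJ} C. M. Elliott and V. Janovsk\'y, A variational inequality approach to Hele-Shaw flow with a moving boundary, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 88 (1981).

\bibitem{FRS} A. Figalli, X. Ros-Oton and J. Serra, Generic regularity of free boundaries for the obstacle problem, \emph{Publ. Math. IH\'ES} 132 (2020); arXiv:1912.00714.

\bibitem{FS} A. Figalli and J. Serra, On the fine structure of the free boundary for the classical obstacle problem, \emph{Invent. Math.} 215 (2019).

\bibitem{FZ} F. Franceschini and W. Zato\'n, $C^\infty$ partial regularity of the singular set in the obstacle problem, arXiv:2102.00923.

\bibitem{GS} F. Gancedo and R. M. Strain, Absence of splash singularities for SQG sharp fronts and the Muskat problem, arXiv:1309.4023.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

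\bibitem{HS} R. Hardt and L. Simon, Area minimizing hypersurfaces with isolated singularities, \emph{J. Reine Angew. Math.} 362 (1985).

\bibitem{Ho} S. D. Howison, Cusp development in Hele-Shaw flow with a free surface, \emph{SIAM J. Appl. Math.} 46 (1986).

\bibitem{KN} D. Kinderlehrer and L. Nirenberg, Regularity in free boundary problems, \emph{Ann. Scuola Norm. Sup. Pisa} (4) 4 (1977).

\bibitem{KM} A. B. J. Kuijlaars and K. T.-R. McLaughlin, Generic behavior of the density of states in random matrix theory and equilibrium problems in the presence of real analytic external fields, \emph{Comm. Pure Appl. Math.} 53 (2000).

\bibitem{Le} H. Lewy, On a variational problem with inequalities on the boundary, \emph{J. Math. Mech.} 17 (1968).

\bibitem{LS} H. Lewy and G. Stampacchia, On the regularity of the solution of a variational inequality, \emph{Comm. Pure Appl. Math.} 22 (1969).

\bibitem{PSU} A. Petrosyan, H. Shahgholian and N. Uraltseva, \emph{Regularity of Free Boundaries in Obstacle-Type Problems}, Grad. Stud. Math. 136, AMS, 2012.

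\bibitem{S1} M. Sakai, Regularity of a boundary having a Schwarz function, \emph{Acta Math.} 166 (1991).

\bibitem{S2} M. Sakai, Regularity of free boundaries in two dimensions, \emph{Ann. Scuola Norm. Sup. Pisa} (4) 20 (1993).

\bibitem{S3} M. Sakai, Small modifications of quadrature domains, \emph{Mem. Amer. Math. Soc.} 206 (2010), no. 969.

\end{thebibliography}

\end{document}
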